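\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6in,9in},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[The $P(\varphi)_2$ field with arbitrary boundary data]{The $P(\varphi)_2$ field with arbitrary boundary data: \\ a boundary Harnack principle \\ and intrinsic ultracontractivity}
\author{Claude}
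\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Euclidean field with a polynomial self-interaction of degree $p\ge4$, at any coupling. Anharmonic oscillators with finitely many degrees of freedom are intrinsically ultracontractive, by a theorem of Davies and Simon \cite{DS}. We show that the $P(\varphi)_2$ Hamiltonian on a circle of length $\ell$ shares this property. Moreover, for small $t$ the logarithm of the $L^1\to L^\infty$ norm of its ground-state semigroup has exact order $\ell\,t^{-(p+2)/(p-2)}$. In the plane we prove that any two Gibbs states, subject to no condition at infinity, have relative density at most $e^{CR}$ in a disc of radius $R$. In particular, every Gibbs state is tempered. The upper bounds all follow from a boundary Harnack principle for partition functions, which is false for the free field. Its proof rests on a quantum version of the Keller-Osserman estimate for semilinear elliptic equations.
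\end{abstract}

\maketitle

\section{Introduction}

We study the influence of boundary data on the \emph{$P(\varphi)_2$ field}, which is obtained by weighting the law $\PP$ of the free field with the factor
\begin{equation}\label{model}
e^{-U(A)}\,,\qquad U(A):=\int_A\wick{P(\varphi(x))}\,dx\,.
\end{equation}
Here $A$ is a bounded subset of a surface $\Sigma$, which is the plane or a flat cylinder. Under $\PP$ the field $\varphi$ is centered Gaussian with covariance $G=(m^2-\Delta)^{-1}$, where $m>0$, and Wick ordering refers to $G$. The real polynomial $P$ is only required to satisfy
\begin{equation}\label{poly}
P(y)=\lambda y^p+\text{terms of lower degree}\,,\qquad \lambda>0\,,\quad p\ge4\ \text{even}\,.
\end{equation}
Thus strong coupling, critical points and coexistence of phases are all allowed. Our estimates are governed by the exponent
\[
\kappa:=\frac{p+2}{p-2}\,.
\]

On the cylinder, \eqref{model} describes the semigroup of a Hamiltonian $H$ with infinitely many degrees of freedom. Nelson's proof that $H$ is bounded below \cite{N1} gave rise to the theory of hypercontractive semigroups and, through \cite{G1}, to logarithmic Sobolev inequalities. These tools concern the \emph{free} vacuum. It is natural to ask what smoothing properties $e^{-tH}$ has relative to its \emph{own} vacuum; such properties are called \emph{intrinsic}. We refer to \cite{DGS,G2} for the history of the subject.

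For finitely many degrees of freedom the answer is well understood, after the work of Eckmann \cite{E}, Rosen \cite{R}, and Davies and Simon \cite{DS}. In particular, the ground-state semigroup of $-\Delta+|x|^p$ maps $L^1$ to $L^\infty$ if and only if $p>2$. This is \emph{intrinsic ultracontractivity}. More recently Gross \cite{G2} developed a perturbation theory for intrinsic hypercontractivity whose constants do not depend on the dimension. As he explains in \cite[Remark 8.24]{G2}, that method does not give sup-norm bounds. As far as we know, it has remained open whether an interacting field can be intrinsically ultracontractive.

In the plane, the states of the model are the solutions of the Dobrushin-Lanford-Ruelle equations, in the form given by Guerra, Rosen and Simon \cite{GRS}. States for general $P$ were constructed in \cite{FS}, and uniqueness theorems were proved in \cite{AHZ} within a class of suitably regular states. Restrictions of this kind are customary for unbounded spins, see \cite{LP}. On a lattice they reflect a real phenomenon, since the spin at a given site can be made as large as one wishes by raising the boundary values. For path measures in one dimension, on the other hand, intrinsic ultracontractivity is known to remove the need for growth conditions \cite{BL}.

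We settle both questions, the smoothing on the circle and the role of conditions at infinity in the plane, by means of a single inequality. The results are as follows:
\begin{itemize}
\item Theorem \ref{harnack}: a \emph{boundary Harnack principle}. Up to a universal factor, the partition function of a band is the product of a function of the data on one side and a function of the data on the other side.
\item Theorem \ref{ultra}: \emph{intrinsic ultracontractivity} of the Hamiltonian on a circle, with the optimal order both in time and in the length of the circle.
\item Theorem \ref{gibbs}: all \emph{Gibbs states} in the plane are locally comparable, at a cost proportional to the perimeter. Hence all of them are tempered.
\end{itemize}

The restriction $p>2$ in \eqref{poly} is necessary. For the free field the quotient of the first excited state by the vacuum is a linear function of $\varphi$, so it is unbounded.

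\begin{remark}\rm
The closest earlier results concern the Langevin dynamics of the model, which runs in an auxiliary time. Bounds and mixing estimates that are uniform in the initial datum were proved for it by Tsatsoulis and Weber \cite{TW}. The idea that superlinear damping yields local bounds on a renormalized field, regardless of boundary data, appears in the work of Moinat and Weber \cite{MW} on the dynamic $\Phi^4_3$ model. Proposition \ref{KO} below is a static estimate of the same kind, with a different proof. Logarithmic Sobolev inequalities for the Langevin dynamics are due to Bauerschmidt and Dagallier \cite{BD}. These works do not treat the semigroup generated by $H$. Note also that Theorem \ref{harnack} says more than a moment bound, since it compares the probabilities of \emph{all} events, however unlikely.
\end{remark}

The finite-dimensional proofs of intrinsic ultracontractivity combine a Sobolev inequality for Lebesgue measure with a pointwise lower bound on the ground state. The first ingredient has no analogue here, so we work in Euclidean space-time instead. Given the boundary data of a band, we expand the field around the solution of the classical field equation. By the theorem of Keller and Osserman \cite{K,O}, that solution is bounded in the interior independently of the data. We then show that the fluctuations around it are bounded by a power \emph{smaller than one} of the size of the data. Iterating over a decreasing family of bands removes the data altogether. The Gaussian tools we need, namely Nelson's stability argument \cite{N1} and the conditioning and checkerboard methods of \cite{GRS}, are classical. No correlation inequalities or cluster expansions are used.

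\subsection{Statements of the main results}

Let $\ell\ge4\pi$. We treat two geometries at once:
\[
\Sigma=\R\times(\R/\ell\mathbb Z)\,,\quad s(x):=x_1\,;\qquad\text{or}\qquad \Sigma=\R^2\,,\quad s(x):=|x|-\frac{\ell}{2\pi}\,.
\]
In both cases $\Gamma:=\{s=0\}$ is a circle of length $\ell$, and for $0<r\le1$ the \emph{band} $D_r:=\{|s|<r\}$ has area $2r\ell$. Shorter circles reduce to these by a dilation, which only rescales $m$ and $P$. The letters $c$ and $C$ denote positive constants that depend on $P$ and $m$ alone and may change from line to line.

If $A$ is open, $\F(A)$ is the $\sigma$-algebra generated by $\varphi(f)$ with $f\in C_c^\infty(A)$. If $A$ is closed, it is the $\PP$-complete $\sigma$-algebra generated by $\varphi(f)$ with $f\in H^{-1}(\Sigma)$ supported in $A$.

\begin{definition}[Boundary weights]
Let $0<t\le1$. An inner weight is a nonnegative $\F(\{s\le-t\})$-measurable random variable $F$. An outer weight is a nonnegative $\F(\{s\ge t\})$-measurable random variable $\Psi$. We set
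\[
Z_t(F,\Psi):=\EE\big[F\,e^{-U(D_t)}\,\Psi\big]\in[0,\infty]\,.
\]
\end{definition}

Our basic inequality places no restriction on the weights. We use the convention $0\cdot\infty=0$.

\begin{theorem}[Boundary Harnack principle]\label{harnack}
For every $t\in(0,1]$, all inner weights $F,F'$ and all outer weights $\Psi,\Psi'$ we have
\begin{equation}\label{cross}
Z_t(F,\Psi)\,Z_t(F',\Psi')\le e^{C\ell t^{-\kappa}}\,Z_t(F,\Psi')\,Z_t(F',\Psi)\,.
\end{equation}
\end{theorem}

On the cylinder, let $\varphi_s:=\varphi(s,\cdot)$ and let $\nu_0$ be the law of $\varphi_0$. The Hamiltonian $H$ acts in $L^2(\nu_0)$ and is the sum of the free Hamiltonian and $\int\wick{P(\varphi_0(y))}\,dy$. We use the following standard facts, for which see \cite{HK}, \cite[Section 5.2]{GJ} and \cite{S}. The operator $H$ is self-adjoint and bounded below. The bottom $E_0$ of its spectrum is a simple eigenvalue, with a normalized eigenfunction $\Omega>0$. Finally, the Feynman-Kac-Nelson formula holds:
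\begin{equation}\label{FKN}
\langle f,e^{-tH}f'\rangle=\EE\big[f(\varphi_0)\,e^{-U(\{0<s<t\})}\,f'(\varphi_t)\big]\qquad\forall f,f'\in L^2(\nu_0)\,.
\end{equation}
The \emph{ground-state semigroup} $S_tf:=e^{tE_0}\,\Omega^{-1}e^{-tH}(\Omega f)$ is a symmetric Markov semigroup for the probability measure $\nu:=\Omega^2\nu_0$.

\begin{theorem}[Intrinsic ultracontractivity]\label{ultra}
For every $t\in(0,1]$ the operator $S_t$ has an integral kernel $k_t$ with respect to $\nu$, and
\begin{equation}\label{kernel}
e^{-C\ell t^{-\kappa}}\le k_t\le e^{C\ell t^{-\kappa}}\qquad\nu\otimes\nu\text{-a.e.}
\end{equation}
Moreover, there exists $t_0>0$, depending only on $P$ and $m$, such that
\begin{equation}\label{sharp}
c\,\ell\,t^{-\kappa}\le\log\|S_t\|_{L^1(\nu)\to L^\infty(\nu)}\le C\,\ell\,t^{-\kappa}\qquad\forall t\in(0,t_0]\,.
\end{equation}
\end{theorem}

Since \eqref{kernel} is deduced from \eqref{cross}, the lower bound in \eqref{sharp} shows that the order $\ell t^{-\kappa}$ in Theorem \ref{harnack} cannot be improved. We record some consequences, writing $\mathcal E(f):=\|(H-E_0)^{1/2}(\Omega f)\|^2$ for the Dirichlet form of $S_t$.

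\begin{corollary}[Functional and spectral bounds]\label{cor}
The following hold.

\noindent(i) For every $\varepsilon\in(0,1]$ and every $f$ in the domain of $\mathcal E$ with $\int f^2\,d\nu=1$,
\[
\int f^2\log f^2\,d\nu\le\varepsilon\,\mathcal E(f)+C\ell\,\varepsilon^{-\kappa}\,.
\]
(ii) If $H\psi=(E_0+\sigma)\psi$ and $\|\psi\|_{L^2(\nu_0)}=1$, then
\[
|\psi|\le\exp\Big\{C\ell\,(1+\sigma/\ell)^{\frac{p+2}{2p}}\Big\}\,\Omega\qquad\nu_0\text{-a.e.}
\]
(iii) The spectral gap of $H$ is at least $e^{-C\ell}$.
\end{corollary}

We now turn to the plane, where $B_R$ is the open disc of radius $R$ centered at the origin. The next definition is that of \cite{GRS}. It is purely local.

\begin{definition}[Gibbs states]\label{defgibbs}
A probability measure $\mu$ on $\mathcal D'(\R^2)$ is a Gibbs state in an open disc $B$ if
\[
\mu=\Psi\,e^{-U(B)}\,\PP\qquad\text{on }\F(B)
\]
for some nonnegative $\F(\R^2\setminus B)$-measurable $\Psi$. It is a Gibbs state if this holds in every disc.
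\end{definition}

By the Markov property of $\PP$, one may equivalently take $\Psi$ to be $\F(\partial B)$-measurable. A Gibbs state in $B$ is also a Gibbs state in every disc contained in $B$.

\begin{theorem}[Gibbs states without conditions at infinity]\label{gibbs}
Let $R\ge1$.

\noindent(i) Any two Gibbs states $\mu,\mu'$ in $B_{R+2}$ satisfy $\mu\le e^{CR}\mu'$ on $\F(B_R)$.

\noindent(ii) If $\mu$ is a Gibbs state, $A\in\F(B_R)$ and $A'\in\F(\R^2\setminus\overline B_{R+2})$, then
\[
e^{-CR}\mu(A)\,\mu(A')\le\mu(A\cap A')\le e^{CR}\mu(A)\,\mu(A')\,.
\]
(iii) Every Gibbs state $\mu$ is concentrated on $\mathcal S'(\R^2)$. It satisfies $\mu(e^{\varphi(f)})\le Ce^{\langle f,Gf\rangle}$ for each test function $f$ supported in a unit disc, wherever that disc is centered.

\noindent(iv) Let $\mu_n$ be any Gibbs states in $B_{R_n}$, with $R_n\to\infty$. Then a subsequence converges to a Gibbs state on every event of $\bigcup_R\F(B_R)$.
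\end{theorem}

Statements (i) and (ii) are elementary for the Ising model. Their content is that the continuum field, although unbounded, behaves in this respect like a system of bounded spins.

\subsection{Plan of the paper}
Section \ref{sec-gauss} collects the Gaussian tools and proves a stability estimate around an arbitrary background field. In Section \ref{sec-KO} we choose the classical solution as background and obtain bounds that do not depend on the boundary weights. Theorem \ref{harnack} is derived from them in Section \ref{sec-harnack}. Theorem \ref{ultra} and Corollary \ref{cor} are proved in Section \ref{sec-ultra}, and Theorem \ref{gibbs} in Section \ref{sec-gibbs}.

\section{Gaussian preliminaries and a stability estimate}\label{sec-gauss}

Throughout this section $0<r\le1$ is fixed. We cut $\Gamma$ into $N:=\lceil\ell\rceil$ arcs of equal length. The \emph{cell} $Q_j$ consists of the points of $D_r$ whose projection on $\Gamma$ lies in the $j$-th arc. For random variables, $\|\cdot\|_2$ is the norm of $L^2(\PP)$.

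\subsection{Markov decomposition and Wick powers}
Let $d_r:=r-|s|$ be the distance to $\partial D_r$. For $x\in D_r$, let $\omega^r_x$ be the exit distribution from $D_r$ of the Brownian motion with generator $\Delta$, started at $x$ and killed at rate $m^2$. Its mass is at most one. Denoting arc length on $\partial D_r$ by $\sigma_r$, we have
\begin{equation}\label{harm}
\omega_x^r\le\frac{C}{d_r(x)}\,\sigma_r\,,\qquad\omega^r_x(A)\le Ce^{-c\operatorname{dist}(x,A)}\,,\qquad\int_{D_r}\omega_x^r\,dx\le4r\,\sigma_r\,.
\end{equation}
The first bound follows by comparison with the Poisson kernel of a half-cylinder, a disc or the exterior of a disc. The second is due to the killing. For the third, note that the left-hand side is rotation invariant and has mass at most $2r\ell$, while each component of $\partial D_r$ has length at least $\ell/2$.

By the Markov property of the free field \cite{N2,S},
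\[
\varphi=X_r+h_r\quad\text{in }D_r\,,\qquad h_r(x)=\varphi(\omega_x^r)\,,
\]
where $X_r$ is a free field in $D_r$ with Dirichlet conditions, independent of $\F(\Sigma\setminus D_r)$. The function $h_r$ is $\F(\Sigma\setminus D_r)$-measurable and smooth, and it solves $(m^2-\Delta)h_r=0$. Its variance is
\begin{equation}\label{gr}
g_r(x)=\int G(x,y)\,\omega_x^r(dy)\le C\big(1+|\log d_r(x)|\big)\,.
\end{equation}
In particular $\int_{Q_j}(1+g_r)^{p/2}\,dx\le C$, and $h_r\in L^p(D_r)$ almost surely.

For the rest of the section, the pair $(X,g)$ stands either for $(X_r,g_r)$ or for $(\varphi,0)$. Accordingly, the \emph{energy space} is $H^1_0(D_r)$ or $H^1(\Sigma)$, with norm $\|v\|_*^2:=\int(|\nabla v|^2+m^2v^2)\,dx$, and $\mathcal L$ is the associated realization of $m^2-\Delta$. For $v$ in the energy space we put $\langle X,v\rangle_*:=X(\mathcal Lv)$. The Cameron-Martin formula reads
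\begin{equation}\label{CM}
\EE\,\Phi(X)=\EE\Big[\Phi(X+v)\,e^{-\langle X,v\rangle_*-\frac12\|v\|_*^2}\Big]\qquad\forall\Phi\ge0\,.
\end{equation}

For $0<\delta\le1/e$ let $X_\delta:=e^{-\delta\mathcal L/2}X$. This is a smooth field with covariance kernel $G^X_\delta:=\int_\delta^\infty e^{-\tau\mathcal L}\,d\tau$. We write $G^X$ for the covariance of $X$, and we omit the superscript when $X=\varphi$. Domain monotonicity of the heat kernel and its explicit form on $\Sigma$ give
\begin{equation}\label{kernels}
\begin{gathered}
0\le G^X_\delta\le G_\delta\le C|\log\delta|\,,\qquad0\le G^X-G^X_\delta\le G-G_\delta\,,\\
\int_\Sigma(G-G_\delta)(x,y)\,dy\le\delta\,,\qquad\int_{\gamma}(G-G_\delta)(x,y)\,d\sigma(y)\le C\sqrt\delta\,,
\end{gathered}
\end{equation}
where $\gamma$ is any level circle of $s$ and $\sigma$ is arc length.

Let $p':=p/(p-1)$, $a\in L^{p'}(Q_j)$ and $1\le k\le p$. With each field Wick ordered by its own covariance, we have
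\begin{equation}\label{wick}
\Big\|\int_{Q_j}a\,\wick{X^k}\Big\|_2\le C\|a\|_{L^{p'}}\,,\qquad\Big\|\int_{Q_j}a\,\big(\wick{X^k}-\wick{X_\delta^k}\big)\Big\|_2\le C\|a\|_{L^{p'}}\,\delta^{\frac1{4p}}\,.
\end{equation}
Indeed, the squares of the left-hand sides are $k!$ times the integrals of $a\otimes a$ against $(G^X)^k$ and against $(G^X)^k-2(G^X_{\delta/2})^k+(G^X_\delta)^k$, respectively. The first kernel is bounded in $L^p(Q_j\times Q_j)$, because $G$ has a logarithmic singularity. The modulus of the second is at most $kG^{k-1}(G-G_\delta)$. The $p$-th power of this quantity is at most $CG^{kp-1/2}(G-G_\delta)^{1/2}$, whose integral is at most $C\sqrt\delta$ by \eqref{kernels} and the Cauchy-Schwarz inequality.

For $\theta\ge0$ consider the polynomial $P_\theta:=\exp(-\frac\theta2\frac{d^2}{dy^2})P$. Setting $b=\sqrt{1+\theta}$ and looking at each monomial, we find
\begin{equation}\label{Ptheta}
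|P_\theta(y)-\lambda y^p|\le C\big(b\,|y|^{p-1}+b^p\big)\,,\qquad|P_\theta^{(k)}(y)|\le C\,(b+|y|)^{p-k}\,.
\end{equation}
Hence for every $f\in L^p(D_r)$ we can define
\[
\U(f;X):=\sum_{k=0}^p\frac1{k!}\int_{D_r}P^{(k)}_{g(x)}(f(x))\,\wick{X^k(x)}\,dx\,.
\]
Summing \eqref{wick} over the cells yields
\begin{equation}\label{UL2}
\|\U(f;X)\|_2\le C\Big(\ell+\int_{D_r}f^p\,dx\Big)\,.
\end{equation}
By Taylor's formula,
\begin{equation}\label{addition}
\sum_{k=0}^p\frac1{k!}P_g^{(k)}(f)\,\wick{X_\delta^k}=P_{g+c_\delta}(f+X_\delta)\,,\qquad c_\delta(x):=G^X_\delta(x,x)\,.
\end{equation}
This identity gives the usual shift and conditioning formulas \cite{GRS}: for $v$ in the energy space,
\begin{equation}\label{shift}
\U(f;X+v)=\U(f+v;X)\,,\qquad U(D_r)=\U(h_r;X_r)\,.
\end{equation}
For the first, let $\delta\to0$ in \eqref{addition}, using \eqref{wick} and the convergence $e^{-\delta\mathcal L/2}v\to v$ in $L^p$. For the second, apply the same identity to a local mollification of $X_r+h_r$ on compact subsets of $D_r$, and then exhaust $D_r$.

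\subsection{Two classical inequalities}
We begin with a quantitative form of Nelson's argument \cite{N1}.

\begin{lemma}\label{nelson}
Let $Y$ and $Y_\delta$, for $0<\delta\le1/e$, belong to the sum of the Wiener chaoses of order at most $p$. Suppose that, for some $A,B\ge1$,
\[
Y_\delta\le A\,|\log\delta|^{p/2}\quad\text{a.s.}\,,\qquad\|Y-Y_\delta\|_2\le B\,\delta^{\frac1{4p}}\,.
\]
Then $\log\EE e^Y\le CA\,[\log(1+A+B)]^{p/2}$.
\end{lemma}

\begin{proof}
Every $\xi$ in the above sum of chaoses satisfies $\PP(|\xi|>y\|\xi\|_2)\le C\exp(-cy^{2/p})$ for $y>0$, see \cite[Theorem 6.7]{J}. For real $n\ge1$ take $\delta=e^{-n}$ and $y=2An^{p/2}$. Then
\[
\PP(Y>y)\le\PP(Y-Y_\delta>1)\le C\exp\big(-cB^{-2/p}e^{n/(2p^2)}\big)\,.
\]
The right-hand side is at most $Ce^{-2y}$ as soon as $n\ge C\log(1+A+B)$. Integrating this tail against $e^y\,dy$ gives the claim.
\end{proof}

The next lemma is a variant of the checkerboard estimate of \cite{GRS}. Call a random variable \emph{localized in $Q_j$} if it is measurable with respect to the variables $X(f)$, where $f$ runs over the bounded functionals on the energy space that annihilate all functions vanishing near $\overline Q_j$. Integrals of Wick powers over $Q_j$ have this property.

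\begin{lemma}\label{checker}
There exists $q\ge1$, depending only on $m$, such that
\[
\EE\prod_{j=1}^NF_j\le\prod_{j=1}^N\big(\EE F_j^q\big)^{1/q}
\]
whenever each $F_j$ is nonnegative and localized in $Q_j$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1]{CDP}: the inequality holds for nonnegative functions of jointly Gaussian vectors, provided their joint covariance matrix is at most $q$ times its block-diagonal part.

Choose cut-off functions $0\le\zeta_j\le1$, equal to one near $\overline Q_j$, with uniformly bounded gradients and with supports of bounded overlap. As $m>0$, we have $\sum_j\|\zeta_jv\|_*^2\le q\|v\|_*^2$. If $f_j$ is a functional as above for the cell $Q_j$, then
\[
\Big\|\sum_jX(f_j)\Big\|_2=\sup_{\|v\|_*=1}\sum_jf_j(\zeta_jv)\le\Big(q\sum_j\|X(f_j)\|_2^2\Big)^{1/2}.
\]
This is the required covariance bound, so the lemma holds when each $F_j$ depends on finitely many variables. In general, condition each $F_j$ on finitely many of its variables, and use martingale convergence and Fatou's lemma.
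\end{proof}

\subsection{Stability around an arbitrary background}
Since $X$ is not a function, its $L^p$ norm is not defined. We replace it by $p$-th powers of averages over curves.

\begin{definition}[Averaging families]\label{family}
A probe is a probability measure $\omega$ that is carried by one cell and by at most two level circles of $s$, and has a bounded density with respect to arc length. We denote by $K(\omega)$ the maximum of one and the supremum of this density. An averaging family is a measurable family of probes $\omega_\xi$, indexed by a space with a measure $\pi$, such that
\begin{equation}\label{famcond}
\int\omega_\xi\,\pi(d\xi)\le dx\,,\qquad\int_{\{\xi\,:\ \omega_\xi(Q_j)=1\}}K(\omega_\xi)^{3/4}\,\pi(d\xi)\le1\quad\forall j\,.
\end{equation}
We associate with it the nonnegative functional $\T(X):=\int X(\omega_\xi)^p\,\pi(d\xi)$. The case $\T=0$ is allowed.
\end{definition}

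For $u\in L^p(D_r)$, we subtract from the interaction the tangent of its leading term at $u$:
\[
\W(u;X):=\U(u;X)-\lambda\int_{D_r}u^p\,dx-\lambda p\int_{D_r}u^{p-1}X\,dx\,.
\]
We also set $\vartheta:=1-\frac1{2p}$. What matters in the following estimate is that $\vartheta<1$.

\begin{proposition}\label{stab}
There exists $\beta>0$, depending only on $\lambda$ and $p$, with the following property. For every averaging family and every $u\in L^p(D_r)$, letting $M:=1+\ell^{-1}\int_{D_r}u^p\,dx$, we have
\[
\log\EE\,e^{4[\beta\T(X)-\W(u;X)]}\le C\ell M^\vartheta\,,\qquad\EE\,\W(u;X)\le C\ell M^\vartheta\,.
\]
\end{proposition}

\begin{proof}
We have $\EE\,\W(u;X)=\int_{D_r}[P_g(u)-\lambda u^p]\,dx$. By \eqref{gr}, \eqref{Ptheta} and H\"older's inequality, this is at most $C\ell M^{1-1/p}$, which proves the second bound.

For the first bound, split $\T=\sum_j\T_j$ and $\W=\sum_j\W_j$ according to the cells. Put
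\[
Y_j:=\beta\T_j-\W_j\,,\qquad M_j:=1+\int_{Q_j}u^p\,dx\,.
\]
Let $\T_{j,\delta}$, $\W_{j,\delta}$ and $Y_{j,\delta}$ be the same expressions with $X_\delta$ in place of $X$. We check the two hypotheses of Lemma \ref{nelson}.

As $p$ is even, there is $c_p>0$ such that, for all real $u$ and $y$,
\[
(u+y)^p-u^p-pu^{p-1}y=p(p-1)\,y^2\int_0^1(1-\tau)(u+\tau y)^{p-2}\,d\tau\ge c_p\,y^p\,.
\]
Take $\beta:=\lambda c_p/2$ and let $b:=\sqrt{1+g+c_\delta}$. By \eqref{addition}, \eqref{Ptheta} and Young's inequality, the integrand of $\W_{j,\delta}$ satisfies
\[
P_{g+c_\delta}(u+X_\delta)-\lambda u^p-\lambda pu^{p-1}X_\delta\ge\beta X_\delta^p-C\big(b\,|u|^{p-1}+b^p\big)\,.
\]
Jensen's inequality and the first condition in \eqref{famcond} give $\T_{j,\delta}\le\int_{Q_j}X_\delta^p\,dx$. Since $\int_{Q_j}b^p\,dx\le C|\log\delta|^{p/2}$, we conclude that
\begin{equation}\label{hyp1}
Y_{j,\delta}\le C\,M_j^{1-1/p}\,|\log\delta|^{p/2}\,.
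\end{equation}

Next, \eqref{wick} and \eqref{Ptheta} imply $\|\W_j-\W_{j,\delta}\|_2\le CM_j\,\delta^{1/(4p)}$. If $\omega$ is a probe and $K=K(\omega)$, then \eqref{kernels} yields
\[
\|X(\omega)-X_\delta(\omega)\|_2^2\le\iint(G-G_\delta)\,d\omega\,d\omega\le CK\sqrt\delta\,.
\]
Splitting $G$ at the scale $1/(eK^2)$, we also get $\|X_\delta(\omega)\|_2^2\le\|X(\omega)\|_2^2\le C(1+\log K)$. These variables are Gaussian, so
\[
\|X(\omega)^p-X_\delta(\omega)^p\|_2\le C(1+\log K)^{\frac{p-1}2}K^{\frac12}\delta^{\frac14}\le CK^{\frac34}\delta^{\frac14}\,.
\]
By the second condition in \eqref{famcond} we arrive at
\begin{equation}\label{hyp2}
\|Y_j-Y_{j,\delta}\|_2\le CM_j\,\delta^{\frac1{4p}}\,.
\end{equation}

In view of \eqref{hyp1} and \eqref{hyp2}, Lemma \ref{nelson} applies to $4qY_j$ and gives
\[
\log\EE e^{4qY_j}\le CM_j^{1-1/p}\,[\log(2+M_j)]^{p/2}\le CM_j^\vartheta\,.
\]
Each $Y_j$ is localized in $Q_j$. Lemma \ref{checker} and concavity therefore show that
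\[
\log\EE e^{4\sum_jY_j}\le C\sum_jM_j^\vartheta\le CN^{1-\vartheta}\Big(\sum_jM_j\Big)^\vartheta\le C\ell M^\vartheta\,.\qedhere
\]
\end{proof}

Taking $X=\varphi$, $u=0$ and $\T=0$, we recover in particular the fact that $e^{-U(D_r)}\in L^4(\PP)$.

\section{Universal bounds of Keller-Osserman type}\label{sec-KO}

Fix $t\in(0,1]$. A \emph{band state} is a probability measure of the form
\[
\mu=\Theta\,e^{-U(D_t)}\,\PP\,,
\]
where $\Theta\ge0$ is bounded and $\F(\Sigma\setminus D_t)$-measurable. None of our estimates will depend on $\Theta$.

Let $r\le t$. The variable $U(D_t\setminus D_r)$ is $\F(\Sigma\setminus D_r)$-measurable. Hence, by \eqref{shift}, the conditional law of $X_r$ under $\mu$, given $\F(\Sigma\setminus D_r)$, is the measure $\gamma_r^h$ evaluated at $h=h_r$, where
\begin{equation}\label{spec}
\gamma_r^h(\Phi):=\frac{\EE\big[\Phi(X_r)\,e^{-\U(h;X_r)}\big]}{z_r(h)}\,,\qquad z_r(h):=\EE\,e^{-\U(h;X_r)}\,.
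\end{equation}
In \eqref{spec}, $h$ is a deterministic \emph{datum}, by which we mean a solution of $(m^2-\Delta)h=0$ that belongs to $L^p(D_r)$. We measure its size by
\[
\Lambda(h):=\frac1\ell\int_{D_r}h^p\,dx\,,\qquad\text{and we write}\quad\Lambda_r:=\Lambda(h_r)\,.
\]

\subsection{Expansion around the classical field}

\begin{lemma}\label{classical}
For every datum $h$ in $D_r$ there exists $v\in H_0^1(D_r)$ such that $u:=h+v$ is smooth in $D_r$ and satisfies
\begin{equation}\label{ubound}
\int_{D_r}u^p\,dx\le\ell\,\Lambda(h)\,,\qquad|u|\le C\,d_r^{-\frac2{p-2}}\,.
\end{equation}
Moreover, for every averaging family,
\begin{equation}\label{fluct}
\gamma_r^h\big(\T(X_r-v)\big)\le C\ell\,(1+\Lambda(h))^\vartheta\,,\qquad|\log z_r(h)|\le C\ell\,(1+\Lambda(h))\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ minimize the coercive, strictly convex functional
\[
J(v):=\frac12\|v\|_*^2+\lambda\int_{D_r}(h+v)^p\,dx
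\]
on $H^1_0(D_r)$. The first bound in \eqref{ubound} follows from $J(v)\le J(0)$. The Euler-Lagrange equation is $\mathcal Lv=-\lambda pu^{p-1}$. Since $h$ is smooth and $v$ lies in every $L^n$ with $n<\infty$, the function $u$ is a smooth solution of
\[
\Delta u=m^2u+\lambda p\,u^{p-1}\qquad\text{in }D_r\,.
\]
We compare it with the usual barrier \cite{K,O,Bre}. Let $\alpha:=2/(p-2)$, $x\in D_r$ and $d<d_r(x)$. In the disc of radius $d$ about $x$, the function
\[
w(y):=C_*\,d^\alpha\big(d^2-|y-x|^2\big)^{-\alpha}\,,\qquad\lambda p\,C_*^{p-2}=4\alpha(1+\alpha)\,,
\]
satisfies $\Delta w\le\lambda pw^{p-1}$ and blows up at the boundary. Thus $\pm u-w$ cannot have a positive maximum, and $|u(x)|\le C_*d^{-\alpha}$. This completes the proof of \eqref{ubound}.

The Euler-Lagrange equation also gives $\langle X_r,v\rangle_*=-\lambda p\int u^{p-1}X_r\,dx$. By \eqref{CM} and \eqref{shift}, for every $\Phi\ge0$,
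\begin{equation}\label{recentre}
\EE\big[\Phi(X_r-v)\,e^{-\U(h;X_r)}\big]=e^{-J(v)}\,\EE\big[\Phi(X_r)\,e^{-\W(u;X_r)}\big]\,.
\end{equation}
We use this with $\Phi=e^{\beta\T}$ and with $\Phi=1$. Jensen's inequality, Proposition \ref{stab} and \eqref{ubound} then yield
\[
\beta\,\gamma_r^h\big(\T(X_r-v)\big)\le\log\frac{\EE e^{\beta\T-\W}}{\EE e^{-\W}}\le\frac14\log\EE e^{4(\beta\T-\W)}+\EE\,\W\le C\ell\,(1+\Lambda(h))^\vartheta\,.
\]
Finally, as $J\ge0$, formula \eqref{recentre} shows that $z_r(h)\le\EE e^{-\W}$, which is controlled by Proposition \ref{stab}. In the other direction $\log z_r(h)\ge-\EE\,\U(h;X_r)$, and \eqref{UL2} applies.
\end{proof}

\subsection{Removing the boundary data}

We can now prove the estimate on which the rest of the paper depends.

\begin{proposition}\label{KO}
Every band state $\mu$ satisfies
\[
\frac1t\int_{t/2}^{3t/4}\mu(\Lambda_r)\,dr\le C\,t^{-\kappa}\,.
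\]
\end{proposition}

\begin{proof}
We first show that, for $t/2<\rho<r\le t$,
\begin{equation}\label{step}
\frac1t\int_{t/2}^{\rho}\mu(\Lambda_{r'})\,dr'\le C\,t\,(r-\rho)^{-\kappa-1}+C\big(1+\mu(\Lambda_r)\big)^\vartheta\,.
\end{equation}
We build an averaging family in $D_r$ out of the exit distributions of the smaller bands. It is indexed by the triples $\xi=(r',x,j)$ with $t/2<r'<r$ and $x\in D_{r'}$, and it is defined by
\[
w_\xi:=\omega_x^{r'}(Q_j)\,,\qquad\omega_\xi:=\frac{\mathbf 1_{Q_j}\,\omega_x^{r'}}{w_\xi}\,,\qquad\pi(d\xi):=\frac{w_\xi}{C_0\,t}\,dx\,dr'\,,
\]
with counting measure in $j$. The last bound in \eqref{harm} and the coarea formula give the first condition in \eqref{famcond}, provided $C_0\ge4$. The other two bounds in \eqref{harm} give $K(\omega_\xi)\le C/(w_\xi\,d_{r'}(x))$ and, for each $j$,
\[
\int_{D_{r'}}w_\xi\,K(\omega_\xi)^{3/4}\,dx\le C\int_{D_{r'}}e^{-c\operatorname{dist}(x,Q_j)}\,d_{r'}(x)^{-3/4}\,dx\le C\,.
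\]
So the second condition holds as well, if $C_0$ is large enough in terms of $m$.

Condition on $\F(\Sigma\setminus D_r)$, and let $u$ and $v$ be given by Lemma \ref{classical} for $h=h_r$. Then $\varphi=u+\psi$ in $D_r$, with $\psi:=X_r-v$, and hence
\[
h_{r'}(x)=\int u\,d\omega_x^{r'}+\psi(\omega_x^{r'})\,.
\]
For $r'\le\rho$, the $p$-th power of the first term is at most $C(r-\rho)^{-\kappa-1}$, by \eqref{ubound} and because $2p/(p-2)=\kappa+1$. As for the second term, $\sum_jw_\xi\le1$ implies $\psi(\omega_x^{r'})^p\le\sum_jw_\xi\,\psi(\omega_\xi)^p$. Integrating in $x$ and $r'$, we obtain
\[
\frac1t\int_{t/2}^\rho\Lambda_{r'}\,dr'\le C\,t\,(r-\rho)^{-\kappa-1}+\frac C\ell\,\T(\psi)\,.
\]
By \eqref{fluct}, the conditional expectation of the last term is at most $C(1+\Lambda_r)^\vartheta$. Taking expectations and using concavity proves \eqref{step}.

Now let
\[
I(\tau):=\frac1t\int_{t/2}^{\tau t}\mu(\Lambda_r)\,dr\,,\qquad\tfrac12<\tau\le1\,.
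\]
The density of $\mu$ belongs to $L^2(\PP)$, and $\sup_r\|\Lambda_r\|_2<\infty$ by \eqref{gr}. Hence $I(1)<\infty$. Given $\tau<\tau+\theta\le1$, there exists $r$ between $(\tau+\theta/2)t$ and $(\tau+\theta)t$ such that $\mu(\Lambda_r)\le2I(\tau+\theta)/\theta$. We apply \eqref{step} with this $r$ and with $\rho=\tau t$. Since $\kappa+1\le2p$ and $\vartheta/(1-\vartheta)=2p-1$, Young's inequality gives
\[
I(\tau)\le C\theta^{-\kappa-1}t^{-\kappa}+C\Big(1+\frac{I(\tau+\theta)}\theta\Big)^\vartheta\le2^{-2p-1}I(\tau+\theta)+C\,\theta^{-2p}\,t^{-\kappa}\,.
\]
Iteration along $\tau_n:=1-2^{-n-2}$ leads to
\[
I(3/4)\le2^{-(2p+1)n}I(1)+Ct^{-\kappa}\sum_{i=0}^{n-1}2^{-i}\,.
\]
We conclude by letting $n\to\infty$.
\end{proof}

\section{Proof of the boundary Harnack principle}\label{sec-harnack}

By Proposition \ref{KO}, the data seen by a smaller band have a controlled size. They can therefore be erased near $\Gamma$ at a controlled cost. This shows that any two band states overlap there.

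\begin{lemma}\label{overlap}
Let $\mu$ and $\mu'$ be band states. Let $\Phi$ be a measurable function of the restriction of $\varphi$ to $D_{t/8}$, with values in $(0,\infty)$. Then
\[
\mu(\Phi)\,\mu'(1/\Phi)\ge e^{-C\ell t^{-\kappa}}\,.
\]
\end{lemma}

\begin{proof}
Proposition \ref{KO} provides $r\in(t/2,3t/4)$ such that
\begin{equation}\label{goodr}
\mu(\Lambda_r)+\mu'(\Lambda_r)\le Ct^{-\kappa}\,.
\end{equation}
Write $X=X_r$. Take $\chi\in C_c^\infty(D_{t/4})$ with $0\le\chi\le1$, $\chi=1$ in $D_{t/8}$ and $|\nabla\chi|\le C/t$. For a datum $h$ in $D_r$, formulas \eqref{CM} and \eqref{shift} with $v=-\chi h$ give
\begin{equation}\label{erase}
\gamma_r^h\big(\Phi(X+h)\big)=\EE\big[\Phi(X)\,e^{-\A(h,X)}\big]\,,
\end{equation}
where
\[
\A(h,X):=\log z_r(h)+\U\big((1-\chi)h;X\big)-\langle X,\chi h\rangle_*+\tfrac12\|\chi h\|_*^2\,.
\]
Testing the equation of $h$ with $\chi^2h$ and using Young's inequality, we get
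\[
\|\chi h\|_*^2=\int_{D_r}|\nabla\chi|^2h^2\,dx\le C\int_{D_{t/4}}\big(h^p+t^{-\kappa-1}\big)\,dx\le C\ell\,\big(\Lambda(h)+t^{-\kappa}\big)\,.
\]
Together with \eqref{UL2} and \eqref{fluct}, this implies
\begin{equation}\label{cost}
\EE\,|\A(h,X)|\le C\ell\,\big(\Lambda(h)+t^{-\kappa}\big)\,.
\end{equation}

Now let $h$, $h'$ and $X$ be independent, where $h$ and $h'$ have the laws of $h_r$ under $\mu$ and $\mu'$, and $X$ is the Dirichlet free field. Denote their joint expectation by $\mathbf E$, and set $\A:=\A(h,X)$ and $\A':=\A(h',X)$. By \eqref{erase} and the inequalities of Cauchy-Schwarz and Jensen,
\[
\mu(\Phi)\,\mu'(1/\Phi)=\mathbf E\big[\Phi(X)e^{-\A}\big]\,\mathbf E\big[\Phi(X)^{-1}e^{-\A'}\big]\ge\big(\mathbf E\,e^{-(\A+\A')/2}\big)^2\ge e^{-\mathbf E|\A|-\mathbf E|\A'|}\,.
\]
The claim follows from \eqref{goodr} and \eqref{cost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
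We may assume that the four weights are bounded above and below by positive constants. Indeed, we can replace $F$ by $(F\wedge n)+\varepsilon$, do the same with the other weights, and let first $\varepsilon\to0$ and then $n\to\infty$. Under this assumption,
\[
\mu:=\frac{F\,\Psi\,e^{-U(D_t)}}{Z_t(F,\Psi)}\,\PP\qquad\text{and}\qquad\mu':=\frac{F'\,\Psi'\,e^{-U(D_t)}}{Z_t(F',\Psi')}\,\PP
\]
are band states. Put
\[
\widehat F:=\EE\big[F\,e^{-U(\{-t<s<0\})}\,\big|\,\F(\Gamma)\big]\,,\qquad\widehat\Psi:=\EE\big[\Psi\,e^{-U(\{0<s<t\})}\,\big|\,\F(\Gamma)\big]\,,
\]
and define $\widehat F'$ and $\widehat\Psi'$ in the same way. These variables are almost surely positive and finite.

Under $\PP$, the $\sigma$-algebras $\F(\{s\le0\})$ and $\F(\{s\ge0\})$ are conditionally independent given $\F(\Gamma)$, see \cite{N2}. Consequently
\[
\EE\big[F\,\Psi\,e^{-U(D_t)}\,\Phi\big]=\EE\big[\widehat F\,\widehat\Psi\,\Phi\big]
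\]
for every $\F(\Gamma)$-measurable $\Phi\ge0$, and likewise for the other three pairs of weights. We choose $\Phi:=\widehat\Psi'/\widehat\Psi$. Up to a null set, it is a function of the field in $D_{t/8}$. We find
\[
\mu(\Phi)=\frac{Z_t(F,\Psi')}{Z_t(F,\Psi)}\,,\qquad\mu'(1/\Phi)=\frac{Z_t(F',\Psi)}{Z_t(F',\Psi')}\,,
\]
so that \eqref{cross} is exactly the conclusion of Lemma \ref{overlap}.
\end{proof}

\section{Proof of the ultracontractivity results for the Hamiltonian}\label{sec-ultra}

In this section $\Sigma$ is the cylinder.

\begin{proof}[Proof of Theorem \ref{ultra}]
By \eqref{FKN} and translation invariance, for nonnegative $f,f'\in L^2(\nu_0)$ we have
\[
\langle f,e^{-tH}f'\rangle=Z_{t/2}\big(f(\varphi_{-t/2}),f'(\varphi_{t/2})\big)\,.
\]
We apply Theorem \ref{harnack} to the pairs $(f,f')$ and $(\Omega,\Omega)$, and then to the pairs $(f,\Omega)$ and $(\Omega,f')$. As $e^{-tH}\Omega=e^{-tE_0}\Omega$, the outcome is
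\[
e^{-C\ell t^{-\kappa}}\langle f,\Omega\rangle\langle f',\Omega\rangle\le e^{tE_0}\langle f,e^{-tH}f'\rangle\le e^{C\ell t^{-\kappa}}\langle f,\Omega\rangle\langle f',\Omega\rangle\,.
\]
Take $f=\Omega\mathbf 1_A$ and $f'=\Omega\mathbf 1_{A'}$. The middle term becomes $\int_AS_t\mathbf 1_{A'}\,d\nu$. By \eqref{FKN}, this is the value on $A\times A'$ of a probability measure on the product space. That measure lies between $e^{-C\ell t^{-\kappa}}\nu\otimes\nu$ and $e^{C\ell t^{-\kappa}}\nu\otimes\nu$ on rectangles, and hence on all measurable sets. This proves \eqref{kernel} and the upper bound in \eqref{sharp}.

For the lower bound, we test the semigroup on configurations with a large spatial mean. The mean $\overline\varphi_s:=\ell^{-1}\int\varphi(s,y)\,dy$ is a centered Gaussian process with covariance $(2m\ell)^{-1}e^{-m|s-s'|}$. For $a\ge1$ let
\[
f:=\mathbf 1_{\{\overline\varphi_0\ge a\}}\,,\qquad\tau:=a^{1-p/2}\,,\qquad b:=\tau a^p=a^2/\tau=\tau^{-\kappa}\,.
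\]
Using the function $f/\Omega$, we see that
\begin{equation}\label{test}
\|S_t\|_{L^1(\nu)\to L^\infty(\nu)}\ge e^{tE_0}\,\frac{\langle f,e^{-tH}f\rangle}{\langle f,\Omega\rangle^2}\,.
\end{equation}

We start with the denominator. In the band $D:=\{0<s<2\}$, which is a translate of $D_1$, take as probes the uniform measures on the $N$ arcs of each level circle. Give each of them the weight $\frac{\ell}{4N}\,ds$. Then $K\le2$ and \eqref{famcond} holds. By Jensen's inequality, $4\T(\varphi)\ge\ell\int_0^2\overline\varphi_s^{\,p}\,ds$. We use \eqref{FKN}, H\"older's inequality with exponents $2,4,4$, and Proposition \ref{stab} with $X=\varphi$ and $u=0$:
\[
\langle f,\Omega\rangle=e^{2E_0}\,\EE\big[f(\varphi_0)\,e^{-U(D)}\,\Omega(\varphi_2)\big]\le e^{2E_0+C\ell}\,\Big(\EE\Big[f(\varphi_0)\,e^{-\beta\ell\int_0^\tau\overline\varphi_s^{\,p}ds}\Big]\Big)^{1/4}.
\]
Let $y:=\tau^{-1}\int_0^\tau\overline\varphi_s\,ds$. Then $\int_0^\tau\overline\varphi_s^{\,p}\,ds\ge\tau y^p$, and $\overline\varphi_0-y$ is a centered Gaussian variable of variance at most $\tau/\ell$. Distinguishing the cases $y\ge a/2$ and $y<a/2$, we bound the last expectation by $e^{-2^{-p}\beta\ell b}+e^{-\ell b/8}$. Thus, for some $c_1>0$,
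\begin{equation}\label{den}
\log\langle f,\Omega\rangle\le2E_0+C\ell-c_1\ell\,b\,.
\end{equation}

For the numerator, let $t\le1$ and fix $\eta\in C_c^\infty(\R)$ with $\eta=1$ on $[0,1]$. We shift the field by $a\eta(s)$ in \eqref{FKN}. By \eqref{CM} we get $\langle f,e^{-tH}f\rangle=\EE[\mathbf 1_Ae^{-Y}]$, where $A:=\{\overline\varphi_0\ge0,\ \overline\varphi_t\ge0\}$ and
\[
Y:=\sum_{k=0}^p\frac{P^{(k)}(a)}{k!}\int_{\{0<s<t\}}\wick{\varphi^k}\,dx+a\,\langle\varphi,\eta\rangle_*+\frac{a^2}2\|\eta\|_*^2\,.
\]
The integral of $G(x,\cdot)^k$ over a level circle is uniformly bounded for $k\ge1$. Hence each of the integrals in $Y$ has $L^2(\PP)$ norm at most $C\ell t$, and $\EE|Y|\le C\ell\,(ta^p+a^2)$. Moreover $\PP(A)\ge1/4$, because $\overline\varphi_0$ and $\overline\varphi_t$ are positively correlated. Jensen's inequality, applied conditionally on $A$, gives
\begin{equation}\label{num}
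\log\langle f,e^{-tH}f\rangle\ge-C_1\ell\,(ta^p+a^2)
\end{equation}
for some $C_1\ge c_1$.

We choose $t=(c_1/C_1)\,\tau$. Since $E_0\le\langle1,H1\rangle=\ell P(0)$, we have $(t-4)E_0\ge-C\ell$. Combining \eqref{test}--\eqref{num}, we obtain
\[
\log\|S_t\|_{L^1(\nu)\to L^\infty(\nu)}\ge\ell\,\big(c_1b-Ca^2\big)\,.
\]
Here $b=a^{1+p/2}$ is a constant multiple of $t^{-\kappa}$, and $a^2/b\to0$ as $a\to\infty$. All small values of $t$ arise in this way, so \eqref{sharp} is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\textit{(i)} We use \cite[Theorem 2.2.3]{D}. Suppose that a symmetric Markov semigroup satisfies $\|S_t\|_{L^2\to L^\infty}\le e^{M(t)}$, with $M$ continuous and decreasing. Then
\[
\int f^2\log f^2\,d\nu\le2t\,\mathcal E(f)+2M(t)
\]
for all $t>0$ and all normalized $f$ in the form domain. By \eqref{kernel} we may take $M(t)=C\ell\,(1+t^{-\kappa})$. It remains to set $t=\varepsilon/2$.

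\noindent\textit{(ii)} We have $\psi/\Omega=e^{t\sigma}S_t(\psi/\Omega)$ and $\|\psi/\Omega\|_{L^1(\nu)}\le1$. Therefore $|\psi|\le e^{t\sigma+C\ell t^{-\kappa}}\Omega$ for $t\le1$. We choose $t=(1+\sigma/\ell)^{-1/(\kappa+1)}$ and note that $\kappa/(\kappa+1)=(p+2)/(2p)$.

\noindent\textit{(iii)} By \eqref{kernel}, $k_1\ge\varepsilon:=e^{-C\ell}$. So $(k_1-\varepsilon)/(1-\varepsilon)$ is a symmetric Markov kernel, and it acts as a contraction of $L^2(\nu)$. On functions of mean zero, the norm of $S_1$ is thus at most $1-\varepsilon\le e^{-\varepsilon}$.
\end{proof}

\section{Proof of the results for Gibbs states in the plane}\label{sec-gibbs}

We apply Theorem \ref{harnack} with $\ell=2\pi(R+1)$ and $t=1$, so that the band is the annulus $\{R<|x|<R+2\}$. We also use the standard fact that $e^{-U(B)}\in L^2(\PP)$ for every disc $B$, see \cite{S}.

\begin{proof}[Proof of Theorem \ref{gibbs}]
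Let $F_0:=e^{-U(B_R)}$, which is an inner weight.

\noindent\textit{(i)} Let $\Psi$ and $\Psi'$ represent $\mu$ and $\mu'$ in $B_{R+2}$, as in Definition \ref{defgibbs}. For $A\in\F(B_R)$ we have $\mu(A)=Z_1(\mathbf 1_AF_0,\Psi)$ and $Z_1(F_0,\Psi)=1$. The same holds for $\mu'$ and $\Psi'$. The claim is \eqref{cross} with $F=\mathbf 1_AF_0$ and $F'=F_0$.

\noindent\textit{(ii)} Suppose first that $A'\in\F(B_{R'}\setminus\overline B_{R+2})$ for some $R'>R+2$. Let $\Psi$ represent $\mu$ in $B_{R'}$, and set $\Psi_0:=\Psi\,e^{-U(B_{R'}\setminus B_{R+2})}$. Then
\[
\mu(A\cap A')=Z_1(\mathbf 1_AF_0,\mathbf 1_{A'}\Psi_0)\,.
\]
Both inequalities follow from \eqref{cross}, with inner weights $\mathbf 1_AF_0$ and $F_0$, and with outer weights $\mathbf 1_{A'}\Psi_0$ and $\Psi_0$ taken in either order. The monotone class theorem extends them to general $A'$.

\noindent\textit{(iii)} The normalization of $e^{-U(B_3)}\PP$ is a Gibbs state in $B_3$. By (i), the Cauchy-Schwarz inequality and the translation invariance of $\PP$,
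\[
\mu(\Phi)\le C\,\|\Phi\|_2
\]
for every $\Phi\ge0$ that depends only on the field in some unit disc. The choice $\Phi=e^{\varphi(f)}$ gives the exponential bound. Next, let $\zeta_n=\zeta(\cdot-n)$, for $n\in\mathbb Z^2$, be a smooth partition of unity with $\zeta\in C_c^\infty(B_1)$. The choice $\Phi=\|\zeta_n\varphi\|_{H^{-1}}$ shows that
\[
\sum_n(1+|n|)^{-3}\,\|\zeta_n\varphi\|_{H^{-1}}<\infty\qquad\mu\text{-a.s.}
\]
Hence $\varphi$ is almost surely a tempered distribution.

\noindent\textit{(iv)} Fix an integer $R$, and compare $\mu_n$ with the normalization of $e^{-U(B_{R+2})}\PP$. By (i), for large $n$ the densities of $\mu_n$ on $\F(B_R)$ are bounded in $L^2(\PP)$. Along a diagonal subsequence they converge weakly, for every $R$. The limits are consistent probability densities, so they define a measure $\mu$ on $\mathcal D'(\R^2)$.

The $\sigma$-algebras $\F(B_R)$ and $\F(\overline B_R)$ agree up to null sets, as one sees by dilating and mollifying. By the Markov property, a measure is therefore a Gibbs state in $B_R$ precisely when its density on $\F(B_R)$ equals $\Psi e^{-U(B_R)}$ for some $\F(\partial B_R)$-measurable $\Psi\ge0$. The square-integrable functions of this form constitute a closed convex subset of $L^2(\PP)$, which is thus weakly closed. It follows that $\mu$ is a Gibbs state.
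\end{proof}

\end{document}
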